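\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{intro}{Theorem}[section]
\newtheorem{cintro}[intro]{Corollary}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[intro]{Question}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\ee}{\mathrm e}
\newcommand{\hh}{\mathcal H}\newcommand{\nn}{\mathcal N}
\newcommand{\vv}{\mathcal V}\newcommand{\xx}{\mathcal X}
\newcommand{\oo}{\mathcal O}\newcommand{\ff}{\mathcal F}
\newcommand{\mm}{\mathfrak M}\newcommand{\sing}{\mathfrak S}
\newcommand{\ball}{\mathsf B}\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}
\title{Diophantine approximation on smooth varieties\\ of large dimension}
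\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $X$ be a smooth projective variety over $\Q$ with a rational point, of degree at least three and of dimension large compared with its degree. We prove Khintchine and Jarn\'{\i}k theorems for approximation by the rational points of $X$. We do the same for approximation by all rational points of the ambient space, and obtain the Hausdorff dimension for every exponent. We also show that the rational points of $X$ equidistribute in almost all balls, down to the smallest possible scale. The proofs combine the circle method with the reduction of plane lattices.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines how well the real points of a smooth variety $X$ of large dimension are approximated by rational points, in the sense of Lebesgue and Hausdorff measure. For quadrics such questions can be translated into the geometry of a locally symmetric space, as in Dru\c tu's paper \cite{Dr}. A smooth hypersurface of higher degree has only finitely many linear automorphisms, and no such translation is available. We instead count pairs of rational points whose distance is comparable to the mean spacing. After a change of basis, given by the reduction of a plane lattice, this becomes a problem about the representation of binary forms by the equations of $X$, to which the circle method applies.

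\subsection{Sets of well approximable points}

The height $\hgt P$ of $P\in\PP^N(\Q)$ is the Euclidean norm of a primitive integer vector representing $P$. The distance between two points of $\PP^N(\R)$ is the least Euclidean distance between unit vectors representing them. An \emph{approximating function} is a positive non-increasing function on $[1,\infty)$ which tends to zero. For approximating functions $\varphi,\psi$ and a variety $X\subset\PP^N$, put
\begin{align*}
\mathcal I_\varphi(X)&=\{\xi\in X(\R)\;;\;\dist(\xi,P)\le\varphi(\hgt P)\text{ for infinitely many }P\in X(\Q)\},\\
\mathcal S_\psi(X)&=\Big\{\xi\in X(\R)\;;\;\dist(\xi,P)\le\frac{\psi(\hgt P)}{\hgt P}\text{ for infinitely many }P\in\PP^N(\Q)\Big\}.
\end{align*}
The first set describes \emph{intrinsic} approximation. The second describes \emph{ambient} approximation, and corresponds in an affine chart to the inequality $\|q\bar x-\bar p\|\le\psi(q)$. We write $\mathcal I_\beta$ when $\varphi(q)=q^{-\beta}$, and $\mathcal S_\alpha$ when $\psi(q)=q^{-\alpha}$.

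\subsection{Known results}

Let $M\subset\R^N$ be a non-degenerate analytic manifold of codimension $R$. Khintchine's theorem for ambient approximation on $M$ is due to Beresnevich \cite{Be} and Beresnevich--Yang \cite{BY}. For $\alpha$ close to $1/N$ their results give
\begin{equation}\label{generic}
\dim_H\mathcal S_\alpha(M)=\frac{N+1}{1+\alpha}-R.
\end{equation}
The lower bound holds for $\alpha<1/R$ by \cite{Be}, and Beresnevich and Datta \cite{BD} have recently extended the underlying count to $\alpha\le 3/(2R+1)$. For hypersurfaces of non-zero curvature, \eqref{generic} holds for $\alpha<1$ by Huang \cite{Hu}.

For larger $\alpha$ the answer depends on arithmetic, because very good approximants to a point of a variety defined over $\Q$ must lie on the variety. Dru\c tu \cite{Dr} proved that the dimension is $(N-1)/(1+\alpha)$ for $\alpha>1$ on a non-degenerate quadric with a rational point, extending the case of the circle \cite{DD}. There are also results for polynomial curves and graphs \cite{BDL,Ti}, and the dimension is now known for all $\alpha$ on the twisted cubic \cite{BS}.

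Intrinsic Khintchine theorems were proved for spheres by Kleinbock and Merrill \cite{KM}, for quadrics by Fishman, Kleinbock, Merrill and Simmons \cite{FKMS}, and for flag varieties by de Saxc\'e \cite{dS}. Ghosh, Gorodnik and Nevo \cite{GGN} treat homogeneous varieties of semisimple groups. All these results use a transitive group action or an explicit parametrization. To our knowledge, even the almost sure intrinsic exponent was not known for any smooth hypersurface of degree at least three with dense rational points and large dimension.

\subsection{Khintchine and Jarn\'{\i}k theorems on varieties of large dimension}

Let $X\subset\PP^N$ be defined by integral forms $F_1,\dots,F_R$ of degrees $2\le d_1\le\dots\le d_R=d$, whose Jacobian matrix has rank $R$ at every non-zero complex common zero. Put $m=\dim X=N-R$ and $D=d_1+\dots+d_R$, and let $\ell$ be the number of distinct degrees. Throughout the paper we assume
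\begin{equation}\label{H}
X(\Q)\neq\emptyset,\qquad D\ge3,\qquad m\ge 2^{d+4\ell+7}D^9 .
\end{equation}
The condition $D\ge 3$ only excludes a single quadric. For a hypersurface the last condition reads $m\ge2^{d+11}d^9$; we have not tried to optimize it.

\begin{intro}\label{T1}
Let $\varphi$ be an approximating function and let $0<s\le m$. Then
$$
\hh^s(\mathcal I_\varphi(X))=\begin{cases}0&\text{if }\sum_{q\ge1}q^{N-D}\varphi(q)^s<\infty,\\[2pt]
\hh^s(X(\R))&\text{if }\sum_{q\ge1}q^{N-D}\varphi(q)^s=\infty.\end{cases}
$$
In particular, almost every point of $X(\R)$ has intrinsic exponent $\beta_X=(N+1-D)/m$, and $\dim_H\mathcal I_\beta(X)=(N+1-D)/\beta$ for all $\beta\ge\beta_X$.
\end{intro}

The anticanonical bundle of $X$ is $\oo(N+1-D)$. So the almost sure exponent for the anticanonical height is $1/\dim X$, the largest value compatible with Manin's conjecture.

\begin{intro}\label{T2}
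Let $\psi$ be an approximating function and let $0<s\le m$. Then $\hh^s(\mathcal S_\psi(X))$ equals $0$ or $\hh^s(X(\R))$ according as the series
$$
\sum_{q\ge1}q^{N-D}\Big(\frac{\psi(q)}q\Big)^s\prod_{i=1}^R\big(1+q^{d_i-1}\psi(q)\big)
$$
converges or diverges. In particular, for every $\alpha\ge1/N$,
\begin{equation}\label{spectrum}
\dim_H\mathcal S_\alpha(X)=\frac{N+1-\sum_{i=1}^R\min(d_i,1+\alpha)}{1+\alpha}.
\end{equation}
\end{intro}

Thus \eqref{generic} persists up to $\alpha=d_1-1$, and the formula changes each time $1+\alpha$ crosses one of the degrees. For $\alpha\ge d-1$ it becomes $(N+1-D)/(1+\alpha)$, which for $D=2$ would be Dru\c tu's value. Neither series is sensitive to constant changes of distance and height, so the theorems also hold in affine charts.

\begin{cintro}
Let $X\subset\PP^N$ be any smooth geometrically integral variety over $\Q$ which has a rational point and lies in no hyperplane. If $\deg X\ge3$ and $\dim X\ge 2^{\deg X+7}(\deg X)^{13}$, then $X$ is of the form above and satisfies \eqref{H}. Hence Theorems \ref{T1}, \ref{T2} and \ref{T3} apply to it.
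\end{cintro}

Indeed, a theorem of Bertram, Ein and Lazarsfeld \cite{BEL} implies that $X$ is cut out by a non-singular system of integral forms as soon as $\dim X>\deg X\,(2\deg X-3)$; see \cite[\S1]{BHB}. Then $\deg X=\prod d_i\ge\max(D,2^\ell)$.

\medskip
\noindent\textit{Outline of proof.} There are about $B^{N+1-D}$ rational points of height at most $B$ on $X$, so their mean spacing is $\rho=B^{-\beta_X}$. This is larger than $1/B$ only by a small power of $B$. The main task is to show that a point has on average $O(1)$ neighbours within distance $\rho$.

Two neighbours are represented by integer vectors $x,y$ with $|y-\lambda x|\ll \rho B$ for some real $\lambda$. For fixed $\lambda$ this is a condition on the pairs $(x_i,y_i)\in\Z^2$. In a reduced basis of $\Z^2$ it says that $(x,y)$ corresponds to a point $(u,v)$ of a box with sides $U\le V$. In these coordinates the equations $F(x)=F(y)=0$ have very large coefficients. We therefore prescribe the whole binary form $F(sx+ty)$, which amounts to a system with \emph{fixed} coefficients in $(u,v)$, and then sum over the binary forms divisible by $st$. This works when $U$ is at least a small power of $B$. The other values of $\lambda$ lie close to rationals with small denominators, and for them we fix $u$ and count $v$.

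The analytic tools come from earlier work. We use Birch's method \cite{Bi}, the treatment of differing degrees by Browning and Heath-Brown \cite{BHB}, and differencing in blocks of unequal size as in Schindler \cite{Sc}. Representations of forms by forms, and the device of fixing the shorter generator of a line, appear in work of Brandes \cite{Br1,Br2}. We prove the uniform version that we need. The final step is a variant of the ubiquity method of \cite{BDV}.

\subsection{Rational points in shrinking balls}

The same count gives a sharp form of Manin--Peyre equidistribution at the real place. We write $\ball(\xi,\Delta)$ for the closed ball of centre $\xi$ and radius $\Delta$.

\begin{intro}\label{T3}
There is a measure $\tau$ on $X(\R)$, with smooth positive density, such that the following holds. If $\Delta=\Delta(B)\to0$ and $\Delta B^{\beta_X}\to\infty$ as $B\to\infty$, then
$$
\int_{X(\R)}\left|\frac{\#\{P\in X(\Q)\cap\ball(\xi,\Delta)\;;\;\hgt P\le B\}}{B^{N+1-D}\,\tau(\ball(\xi,\Delta))}-1\right|d\tau(\xi)\longrightarrow0 .
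$$
\end{intro}

The range is optimal, since almost all the balls are empty when $\Delta B^{\beta_X}\to0$. For fixed balls the asymptotic formula is in \cite{Bi,BHB}. For quadrics, Huang, Schindler and Shute \cite{HSS} obtain equidistribution around any fixed centre for $\Delta\ge B^{-1/2+\eps}$, a range which is optimal for individual centres.

\subsection{Open question}

Our bound on $m$ comes from Weyl differencing. It is exponential in the degree, as in \cite{Bi,BHB}.

\begin{ques}
Does Theorem \ref{T1} hold when $\dim X\ge2\deg X-1$, the range in which Browning and Heath-Brown conjecture the Manin--Peyre formula?
\end{ques}

\subsection{Organization of the paper}

Section \ref{prel} contains the geometric preliminaries, and Section \ref{exp} the estimates from the circle method. The count of pairs, Proposition \ref{pairs}, is proved in Section \ref{secpairs}. The three theorems are deduced in Section \ref{metric}.

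\section{Preliminaries on non-singular systems}\label{prel}

\subsection{Notation and conventions}

Put $n=N+1$, $F=(F_1,\dots,F_R)$ and $\ee(t)=\exp(2\pi it)$. We write $|\cdot|$ for the Euclidean norm, $|\cdot|_\infty$ for the max-norm, $\|\cdot\|$ for the max-distance to the nearest integer vector, and $\hat x=x/|x|$. Implied constants may depend on $F$ and on the weight functions. A family of weights is \emph{bounded} if the supports lie in a fixed compact set and each derivative is uniformly bounded.

Let $\xx=\{\xi\in\R^n\;;\;|\xi|=1,\ F(\xi)=0\}$, a double cover of $X(\R)$. Let $\omega=dx/dF$ be the Leray measure on the real cone $\{x\ne0\;;\;F(x)=0\}$. In polar coordinates $d\omega=t^{n-D-1}dt\,d\mu(\xi)$, where $\mu$ has smooth positive density on $\xx$. We fix the constants
\begin{equation}\label{constants}
\kappa=3\cdot4^\ell D^2,\qquad \eps=\frac1{20\kappa D^2},\qquad \sigma=\frac1{\kappa D^3},\qquad r_0=3\cdot2^dD\kappa .
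\end{equation}
Hypothesis \eqref{H} implies $m\ge8\cdot2^dD^5\kappa^2$, and in particular
\begin{equation}\label{numbers}
\frac2N<\frac Dm<\eps,\qquad \frac{(r_0+R)D}{m}\le\frac\sigma2 .
\end{equation}
We shall also use $2R\le D$.

\subsection{Ranks}

Consider a family of symmetric $e$-linear forms $\Gamma_\nu$ on $\C^n$. A tuple $h=(h_1,\dots,h_{e-1})$ is \emph{degenerate} if the linear forms $\Gamma_\nu(h,\cdot)$ are linearly dependent. The \emph{rank} of the family is the codimension of the variety of degenerate tuples; it is infinite if there are none. If the rank is at least $r$, there are $O(Y^{(e-1)n-r})$ degenerate integer tuples of size at most $Y\geq1$. This trivial bound is uniform in the coefficients, since the variety is defined by boundedly many equations of bounded degree.

The \emph{polar form} of a form $G$ of degree $e$ is $\partial_{h_1}\cdots\partial_{h_e}G$, and the rank of a family of forms of equal degree is that of their polar forms. Call $u\in\Z^n$ \emph{good} if for each $e\ge1$ the family
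\begin{equation}\label{family}
(F_i)_{d_i=e},\quad(\partial_uF_i)_{d_i=e+1}
\end{equation}
has rank at least $r_0$, and \emph{bad} otherwise. The zero vector is bad.

\begin{lemma}\label{rank}
For each $e$ the family $(F_i)_{d_i=e}$ has rank at least $n-R$. The number of bad $u$ with $|u|\le U$ is $O((1+U)^{r_0+R})$.
\end{lemma}

\begin{proof}
The locus $\mathcal B\subset\C^n$ where $\nabla F$ has rank less than $R$ is a cone which meets $F=0$ only at the origin. Hence $\dim\mathcal B\le R$. The degenerate tuples for $(F_i)_{d_i=e}$ form a cone whose intersection with the diagonal lies in $\mathcal B$. Every component contains the origin, so it has codimension at least $n-R$.

The same argument applies to the cone of those $(u,h)\in(\C^n)^e$ for which $h$ is degenerate for \eqref{family}. This cone therefore has dimension at most $(e-1)n+R$. The $u$ whose fibre has dimension greater than $(e-1)n-r_0$ thus lie in a fixed variety of dimension less than $r_0+R$.
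\end{proof}

\subsection{A generic condition on tangent spaces}

The form $F_1$ may be independent of some directions. Put $\mathcal K=\{u\in\R^n\;;\;\partial_uF_1=0\}$. Let $\oo\subset\R^n\setminus\{0\}$ be the open cone on which $\nabla F(x)$ has rank $R$ and is injective on $\mathcal K$.

\begin{lemma}\label{open}
The complement of $\oo$ has $\omega$-measure zero.
\end{lemma}

\begin{proof}
The gradient of $F_1$ vanishes on $\mathcal K\otimes\C$, so this space meets the complex cone $F=0$ only at the origin. Projection along it is therefore finite on the cone. In characteristic zero it is then injective on tangent spaces outside a subvariety of smaller dimension.
\end{proof}

\section{Exponential sums}\label{exp}

\subsection{Admissible systems}

Let $z$ consist of one block of $n$ variables with scale $U\ge1$, or of two such blocks with scales $1\le U\le V$. Write $z^*$ for $z$ with each block divided by its scale, and $\vv$ for $U^n$ or $(UV)^n$ respectively.

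Let $G_1,\dots,G_k\in\Z[z]$ have degrees $1\le e_\nu\le d$. Suppose that the leading part of $G_\nu$ is homogeneous in each block, and call its multidegree the \emph{type} of $G_\nu$. For type $(i,j)$ put
$$M_\nu=U^iV^j,\qquad \Gamma_\nu(h_1,\dots,h_{i+j})=\partial_{h_1}\cdots\partial_{h_{i+j}}G_\nu,$$
where the first $i$ derivatives act on the first block and the others on the second. With one block, $j=0$. Put $M=\prod M_\nu$. We call the system \emph{admissible}, with parameters $L\ge1$ and $r\in\mathbb N$, if the following hold with $K=r/2^d$.
\begin{itemize}
\item[(A1)] As a polynomial in $z^*$, each $G_\nu/M_\nu$ has coefficients $O(L)$.
\item[(A2)] The $\Gamma_\nu$ are symmetric, and those of any one type have rank at least $r$.
\item[(A3)] $3\cdot2^{\ell'}\sum e_\nu\le\kappa$, where $\ell'$ is the number of distinct $e_\nu$.
\item[(A4)] $K\ge\kappa(k+1)+1$ and $M\le U^{(K-1)/\kappa}$.
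\end{itemize}
Let $W$ belong to a bounded family of weights, and let $G_0$ be any real polynomial of degree less than all the $e_\nu$. Put
$$
S(\alpha)=\sum_zW(z^*)\,\ee\Big(G_0(z)+\sum_{\nu=1}^k\alpha_\nu G_\nu(z)\Big),\qquad\alpha\in(\R/\Z)^k .
$$
Let $\mm(Q)$ be the set of $\alpha$ for which some positive integer $q\le Q$ satisfies $\|q\alpha_\nu\|\le Q/M_\nu$ for all $\nu$. Its measure is $O(Q^{k+1}/M)$. The constants in this section depend on the system only through $n,k,r$ and the constant in (A1), and they do not depend on $G_0$.

\subsection{Weyl differencing}

We use Davenport's shrinking lemma \cite[Lemma 12.6]{Da} in the following form. For a real symmetric $n\times n$ matrix $\gamma$, let $\mathsf N(P,\eta)$ be the number of $h\in\Z^n$ with $|h|_\infty<P$ and $\|\gamma h\|<\eta$. Then
\begin{equation}\label{dav}
\mathsf N(\theta P,\theta\eta)\gg_n\theta^n\,\mathsf N(P,\eta)\qquad\text{if }P>1,\quad P\eta\le1,\quad0<\theta\le1.
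\end{equation}

\begin{lemma}\label{weyl}
There is a constant $Y_0$ with the following property. If the system is admissible, $\max(L,Y_0)\le Y\le U^{1/\kappa}$ and $|S(\alpha)|\ge Y^{-K}\vv$, then $\alpha\in\mm(Y^\kappa)$.
\end{lemma}

\begin{proof}
We treat the degrees $e$ which occur in decreasing order. Suppose that $q\le Q$ satisfies $\|q\alpha_\nu\|\le Q/M_\nu$ whenever $e_\nu>e$; initially $q=Q=1$. Let $k_e$ be the number of $\nu$ with $e_\nu=e$. We shall find
$$q'\le Q'=Y^{ek_e+5}Q^2$$
with $\|q'\alpha_\nu\|\le Q'/M_\nu$ whenever $e_\nu\ge e$. By (A3), all the successive values of $Q'$ are at most $Y^\kappa\le U$, so this proves the lemma. Put $Q_1=Y^2Q$, so that $YQ_1^2\le U$.

\smallskip
\textit{Step 1.} Fix a type $\pi$ of degree $e$. Let $U_1\le\dots\le U_e$ be the scales of the blocks on which $h_1,\dots,h_e$ act, and put $M_\pi=U_1\cdots U_e$. Apply van der Corput's inequality $e-1$ times, with shifts $|h_j|_\infty<P_j$ in these blocks, where $P_1=U_1/Q_1$ and $P_j=U_j$ for $j\ge2$. This gives
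\begin{equation}\label{vdc}
Y^{-r/2}\le\Big|\frac{S(\alpha)}{\vv}\Big|^{2^{e-1}}\ll\mathop{\mathbb E}_{h}\Big|\frac1\vv\sum_zW_h(z^*)\,\ee\Big(\Delta_h\Big(G_0+\sum_\nu\alpha_\nu G_\nu\Big)(z)\Big)\Big|.
\end{equation}
Here $\mathbb E$ is the mean over $h=(h_1,\dots,h_{e-1})$, $\Delta_h$ is the iterated difference, and the weights $W_h$ form a bounded family. For $e=1$ the tuple $h$ is empty.

Regard the phase as a function of the block of scale $U_e$, any other block being fixed. Polynomials of lower degree, and those of degree $e$ and of another type, contribute constants. Those of type $\pi$ contribute a constant and the linear form
$$\Lambda_h=\sum_{\nu\text{ of type }\pi}\alpha_\nu\Gamma_\nu(h,\cdot),$$
which we identify with a vector in $\R^n$. For $e_\nu>e$ write $\alpha_\nu=(a_\nu+\theta_\nu)/q$, with $a_\nu\in\Z$ and $|\theta_\nu|\le Q/M_\nu$. Restrict the block to a residue class $z_0+qz_1$. The terms with $a_\nu/q$ are then constant modulo one. By (A1), the function
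$$W_h(z^*)\,\ee\Big(\sum_{e_\nu>e}\theta_\nu\Delta_hG_\nu(z)/q\Big)$$
has derivatives of order $j$ in $z_1$ of size $O((LQ/U_e)^j)$. Summing by parts $r$ times, we bound the absolute value in \eqref{vdc} by
$$O\big((1+U_e\|q\Lambda_h\|/(LQ))^{-r}\big).$$
This is $O(Y^{-r})$ unless $\|q\Lambda_h\|<Q_1/U_e$. If $Y_0$ is large, the last inequality therefore holds for a proportion $\gg Y^{-r/2}$ of the tuples $h$.

\smallskip
\textit{Step 2.} If $e\ge2$, apply \eqref{dav} to $h_1,\dots,h_{e-1}$ in turn, with $\theta=Y/P_j$. The relevant matrices are symmetric by (A2). The condition $P\eta\le1$ holds the first time because $U_1\le U_e$. After that step $\eta\le YQ_1^2/(U_1U_e)\le1/U_e$, so it continues to hold. We obtain $\gg Y^{(e-1)n-r/2}$ tuples with
\begin{equation}\label{shrunk}
|h_j|_\infty<Y,\qquad\|q\Lambda_h\|<Y^{e-1}Q_1^2/M_\pi .
\end{equation}
By (A2) one of them is not degenerate. If $e=1$, the empty tuple satisfies \eqref{shrunk} and is not degenerate.

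\smallskip
\textit{Step 3.} Let $k_\pi$ be the number of polynomials of type $\pi$. The integer matrix of the linear forms $\Gamma_\nu(h,\cdot)$ has rank $k_\pi$ and entries $O(Y^e)$. Let $q_\pi\ll Y^{ek_\pi}$ be the absolute value of a non-zero maximal minor. By Cramer's rule,
$$\|qq_\pi\alpha_\nu\|\ll Y^{ek_\pi-1}Q_1^2/M_\pi\qquad\text{for $\nu$ of type $\pi$}.$$
For large $Y_0$ the integer $q'=q\prod_\pi q_\pi$, the product being over the types of degree $e$, has the required properties.
\end{proof}

\subsection{Counting results}

Write $G=(G_1,\dots,G_k)$.

\begin{proposition}\label{circle}
Suppose that the system is admissible.
\begin{itemize}
\item[(1)] If $\max(L,Y_0)\le Y\le U^{1/\kappa}$, the integral of $|S|$ over the complement of $\mm(Y^\kappa)$ is $O(\vv/(MY))$.
\item[(2)] If $L^\kappa\le U$, then for every $f\in\Z^k$ the number of integer solutions of $G(z)=f$ with $|z^*|\ll1$ is $O(L^{\kappa(k+1)}\vv/M)$.
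\item[(3)] Suppose that the $G_\nu$ are fixed and homogeneous in each block. For $a\in(\Q/\Z)^k$ let $C(a)$ be the mean value of the periodic function $\ee(a\cdot G(z))$ on integer vectors. Then $\sum|C(a)|<\infty$. The image of the measure $W(z)dz$ under $G$ has a continuous density $J_W$, and the $J_W$ are uniformly bounded and equicontinuous. As $U\to\infty$, uniformly in $f$ and $W$,
$$
\sum_{G(z)=f}W(z^*)=\frac\vv M\Big(J_W\Big(\frac{f_1}{M_1},\dots,\frac{f_k}{M_k}\Big)\sum_aC(a)\,\ee(-a\cdot f)+o(1)\Big).
$$
\end{itemize}
\end{proposition}

\begin{proof}
(1) Put $Y_j=2^jY$, and let $j_0$ be the last index with $Y_{j_0}\le U^{1/\kappa}$. By Lemma \ref{weyl} and (A4), for $j<j_0$ the set $\mm(Y_{j+1}^\kappa)\setminus\mm(Y_j^\kappa)$ contributes $O(Y_j^{\kappa(k+1)-K}\vv/M)=O(\vv/(MY_j))$. Outside $\mm(Y_{j_0}^\kappa)$ we have $|S|\ll U^{-K/\kappa}\vv\le\vv/(MY)$.

(2) For a suitable $W\geq0$ the count is at most $\int|S|$. Apply (1) with $Y=\max(L,Y_0)$ and use the trivial bound on $\mm(Y^\kappa)$. If $U<Y_0^\kappa$, then $M$ is bounded and the claim is trivial.

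(3) Take $G_0=0$ and put $I_W(\gamma)=\int W(z)\ee(\gamma\cdot G(z))dz$. For fixed $Q$ and large $U$, the set $\mm(Q)$ is the disjoint union of the boxes $\alpha_\nu=a_\nu+\gamma_\nu/M_\nu$ given by
$$\operatorname{ord}(a)\max(1,|\gamma|_\infty)\le Q.$$
Splitting into residue classes and using Riemann sums, we find that $S(\alpha)=\vv(C(a)I_W(\gamma)+o(1))$ on these boxes. Apply (1) to $\mm(Q)\setminus\mm(Y^\kappa)$, and let first $U$ and then $Q$ tend to infinity. This shows that the part of $\sum_a\int|C(a)I_W(\gamma)|\,d\gamma$ with $\operatorname{ord}(a)\max(1,|\gamma|_\infty)>Y^\kappa$ is $O(1/Y)$.

Taking one non-zero $W\geq0$ gives $\sum|C(a)|<\infty$. The term $a=0$ shows that the $I_W$ are integrable with uniformly small tails. Their Fourier transforms are the densities $J_W$, which therefore have the stated properties. Finally the sum to be evaluated is $\int S(\alpha)\ee(-\alpha\cdot f)d\alpha$. Split the integral at $\mm(Y^\kappa)$, and let first $U$ and then $Y$ tend to infinity.
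\end{proof}

For a real parameter $B\ge1$ and a \emph{number} $\psi\ge0$, put
\begin{gather*}
E_i=\psi B^{d_i-1},\qquad Z=Z(B,\psi)=\{x\in\Z^n\;;\;|F_i(x)|\le E_i\text{ for all }i\},\\
\Pi=\prod_i(1+E_i),\qquad\nn=\nn(B,\psi)=B^{n-D}\Pi,\qquad\rho=\nn^{-1/m}.
\end{gather*}
The system $F$ is admissible, with one block of scale $B$, $L=1$ and $r=n-R$. Let $C_F(a)$ be its coefficients in Proposition \ref{circle}(3), and let $\sing=\sum_aC_F(a)$ be the singular series. It is an absolutely convergent product of local densities. These are positive by Hensel's lemma, since $X$ has a smooth rational point. Hence $\sing>0$.

\begin{cor}\label{first}
Let $w\in C_c^\infty(\R^n\setminus\{0\})$ be non-negative.
\begin{itemize}
\item[(1)] The number of $x\in Z$ with $|x|\ll B$ is $O(\nn)$.
\item[(2)] If $\psi=0$, then $\nn^{-1}\sum_{x\in Z}w(x/B)\to\sing\int w\,d\omega$ as $B\to\infty$.
\item[(3)] There is $c>0$, depending only on $F$, such that uniformly for $0\le\psi\le B^{-1/N}$,
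$$\nn^{-1}\sum_{x\in Z}w(x/B)\ge c\int w\,d\omega-o(1).$$
\end{itemize}
\end{cor}

\begin{proof}
Parts (1) and (2) follow from Proposition \ref{circle}, since $J_w(0)=\int w\,d\omega$. By absolute convergence there is $q_0$ such that $\sum_aC_F(a)\ee(-a\cdot f)\ge\sing/2$ for all $f\in q_0\Z^R$. There are $\gg\Pi$ such vectors with $|f_i|\le E_i$, and they satisfy $f_i/B^{d_i}\to0$. Summing over them gives (3).
\end{proof}

\section{Pairs of nearby points}\label{secpairs}

\subsection{The main estimate}

\begin{proposition}\label{pairs}
Let $w\in C_c^\infty(\oo)$ and $\Theta\in C_c^\infty(\R^n)$ be non-negative. Fix $A\ge1$ and put $\delta=A\rho$. For $0\le\psi\le B^{-1/N}$ define
$$
\Sigma=\sum_{x,y\in Z}w(x/B)\,w(y/B)\,\Theta\Big(\frac{\hat x-\hat y}\delta\Big).
$$
Then the following hold for all $B\geq B_0(A,w,\Theta)$.
\begin{itemize}
\item[(1)] $\Sigma\ll_A\nn$, uniformly in $\psi$.
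\item[(2)] If $\psi=0$, then, with an implied constant independent of $A$,
$$
\Sigma=\sing^2\nn^2\iint w(x)w(y)\,\Theta\Big(\frac{\hat x-\hat y}\delta\Big)d\omega(x)\,d\omega(y)+O(\nn).
$$
\end{itemize}
\end{proposition}

The proof occupies the rest of this section. Put $H=\delta B$. Since $m=n-1-R$,
\begin{equation}\label{Hsize}
(H/A)^m=B^{-1}\prod_i\frac{B^{d_i-1}}{1+E_i}\asymp B^{-1}\prod_i\min(B^{d_i-1},1/\psi).
\end{equation}
As $m+R=N$, it follows that for large $B$
\begin{equation}\label{Hbounds}
\psi\le B^{-1/N}\ll H\le B^{D/m}\le B^\eps.
\end{equation}
Moreover $H\ll_A1$ if $\psi\ge B^{-1/R}$. If $\psi=0$ then $H\to\infty$, because $D-R\ge2$.

\subsection{A family of plane lattices}

Fix a non-negative $w_0\in C_c^\infty(\R)$ of integral one. For real $\lambda$ define
$$
W_\lambda(x',h)=w(x')\,w(\lambda x'+\delta h)\,\Theta\Big(\frac{\widehat{x'}-\widehat{\lambda x'+\delta h}}{\delta}\Big)\,w_0\Big(\frac{\langle x',h\rangle}{|x'|^2}\Big).
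$$
The factor $\Theta$ bounds the component of $h$ orthogonal to $x'$, and the factor $w_0$ bounds the other component. For small $\delta$ the $W_\lambda$ thus form a bounded family, independently of $A$. They vanish unless $\lambda$ lies in a fixed compact interval $I\subset(0,\infty)$. Put
$$\mathcal W_\lambda(x,y)=W_\lambda\Big(\frac xB,\frac{y-\lambda x}H\Big),\qquad \Sigma(\lambda)=\sum_{x,y\in Z}\mathcal W_\lambda(x,y).$$
Integration of the factor $w_0$ gives
\begin{equation}\label{lambda}
w(x/B)\,w(y/B)\,\Theta\Big(\frac{\hat x-\hat y}\delta\Big)=\frac1\delta\int_I\mathcal W_\lambda(x,y)\,d\lambda,\qquad
\Sigma=\frac1\delta\int_I\Sigma(\lambda)\,d\lambda .
\end{equation}
The expected size of $\Sigma(\lambda)$ is
\begin{equation}\label{Xi}
\Xi=(BH)^n\prod_i\frac{(1+E_i)^2}{B^{2d_i-1}H},\qquad\text{and}\qquad \frac{\Xi}{\delta}=\delta^m\nn^2=A^m\nn .
\end{equation}

Let $s,t$ be indeterminates. Give the real linear forms in $s,t$ the Euclidean norm $\|\cdot\|_\lambda$ for which $B(s+\lambda t)$ and $Ht$ are orthonormal. Thus
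$$
\|as+a't\|_\lambda^2=(a/B)^2+((a'-\lambda a)/H)^2,\qquad\|s\|_\lambda\asymp\|t\|_\lambda=1/H .
$$
For a binary form of higher degree, let $\|\cdot\|_\lambda$ be the norm of its coefficient vector with respect to the monomials in these two forms. In bounded degree we have $\|fg\|_\lambda\asymp\|f\|_\lambda\|g\|_\lambda$.

The integral linear forms make up a lattice of covolume $1/(BH)$. Choose a reduced basis $p_1=as+a't$, $p_2=bs+b't$, and write
$$\|p_1\|_\lambda=1/U\ \ge\ \|p_2\|_\lambda=1/V.$$
Then $UV\asymp BH$, and $Up_1,Vp_2$ are unit vectors at an angle between $\pi/3$ and $2\pi/3$. The identity $sx+ty=p_1u+p_2v$, that is
$$
x=au+bv,\qquad y=a'u+b'v,
$$
defines a unimodular change of variables. Under it $(x/B,(y-\lambda x)/H)$ is the image of $(u/U,v/V)$ under a matrix in a fixed compact subset of $GL_2(\R)$. So $\mathcal W_\lambda$, as a function of $(u/U,v/V)$, belongs to a bounded family.

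We call $\lambda$ \emph{balanced} if $U\ge B^\eps$, and \emph{skew} otherwise.

\subsection{Balanced lattices}\label{balanced}

Let $\ff$ be the lattice of $R$-tuples of integral binary forms of degrees $d_1,\dots,d_R$, and let $\ff_0$ be the sublattice of tuples divisible by $st$. For $f\in\ff$, let $\mathsf r(f)$ be the sum of $\mathcal W_\lambda(x,y)$ over the integer pairs with $F(sx+ty)=f$. Then $\Sigma(\lambda)$ is the sum of $\mathsf r(f)$ over the $f$ satisfying
\begin{equation}\label{fcond}
|f_i(1,0)|\le E_i,\qquad|f_i(0,1)|\le E_i,\qquad\|f_i\|_\lambda\ll1 .
\end{equation}

The coefficients of $F_i(p_1u+p_2v)$, as a form in $p_1,p_2$, are fixed bihomogeneous polynomials in $(u,v)$. The multilinear form $\Gamma$ attached to each of them is the polar form of $F_i$. They make up a system of $D+R$ polynomials, with
$$
\vv=(UV)^n,\qquad M=\prod_i(UV)^{d_i(d_i+1)/2}\le B^{D^2}.
$$
For balanced $\lambda$ this system is admissible with $L=1$ and $r=n-R$. Indeed, (A2) is Lemma \ref{rank}, and (A3) holds because $\sum e_\nu\le D(D+1)$. Condition (A4) holds because $K\ge8D^5\kappa^2$, so that $\eps(K-1)/\kappa\ge D^2$. In particular $\mathsf r(f)\ll\vv/M$.

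\begin{lemma}\label{balup}
The integral of $\Sigma(\lambda)$ over the balanced $\lambda$ is $O(\Xi)$.
\end{lemma}

\begin{proof}
Two forms $f_i$ satisfying \eqref{fcond} and having the same extreme coefficients differ by $st\,g$, where $g$ is integral of degree $d_i-2$ and $\|g\|_\lambda\ll H^2$. The coefficient of $p_1^{d_i-2-j}p_2^j$ in $g$ is an integer of size $O(H^2U^{d_i-2-j}V^j)$. By \eqref{numbers} and \eqref{Hbounds}, $H^2U\gg1$. If $d_i\ge3$ or $H\ge1$, the number of possible $f_i$ is therefore
\begin{equation}\label{fcount}
\ll(1+E_i)^2H^{2(d_i-1)}(UV)^{(d_i-1)(d_i-2)/2}.
\end{equation}
The product of these bounds, multiplied by $\vv/M$, is $\asymp\Xi$.

It remains to consider $d_i=2$ and $H<1$. Then $R\ge2$, and \eqref{Hsize} gives $E:=\psi B\gg B^{1/2}$. Write $f_i=c_0s^2+c_1st+c_2t^2$. Evaluation at $(-\lambda,1)$ shows that
$$c_0\lambda^2-c_1\lambda+c_2=O(H^2).$$
Thus $c_0,c_1=O(E)$, and they leave $O(1)$ choices for $c_2$. By Dirichlet's theorem there is a reduced fraction $p/q$ with $q\le E$ and $|\lambda-p/q|\le1/(qE)$. For fixed $c_0$, any $q$ consecutive integers contain $O(1+qH^2)$ possible values of $c_1$. Hence there are $O(E^2(q^{-1}+H^2))$ forms $f_i$, and \eqref{fcount} holds if $q\ge H^{-2}$.

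The remaining $\lambda$ have measure $O(H^{-2}/E)$, and for them $\Sigma(\lambda)\ll H^{-2R}\Xi$. This suffices, since $H^{-2R-2}/E\ll B^{(2R+2)/N-1/2}\ll1$.
\end{proof}

\begin{lemma}\label{balasym}
If $\psi=0$ then, uniformly for balanced $\lambda$,
$$\Sigma(\lambda)=\sing^2\iint\mathcal W_\lambda\,d\omega\,d\omega+o(\Xi).$$
\end{lemma}

\begin{proof}
Here $\Sigma(\lambda)=\sum_{f\in\ff_0}\mathsf r(f)$. Proposition \ref{circle}(3), written without reference to a basis, says that
$$
\mathsf r(f)=J(f)\sum_\chi C(\chi)\overline{\chi(f)}+o(\vv/M).
$$
In this formula $\chi$ runs over the characters of $\ff$ of finite order, and $C(\chi)$ is the mean of $\chi(F(sx+ty))$ over $(x,y)\in\Z^{2n}$. The function $J$ is the continuous density of the image of $\mathcal W_\lambda\,dx\,dy$ in $\ff\otimes\R$, where $\ff$ has covolume one. The numbers $C(\chi)$ are absolutely summable and independent of $\lambda$. The functions $MJ/\vv$ are bounded, supported on $\|f\|_\lambda\ll1$, and equicontinuous for $\|\cdot\|_\lambda$. By \eqref{fcount} only $O(\Xi M/\vv)$ elements of $\ff_0$ are involved, so the error terms add up to $o(\Xi)$.

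The lattice $\ff_0$ has a basis given by the forms $st\,p_1^{d_i-2-j}p_2^j$. Their norms are $O(H^{-2})$, which tends to zero. Fix $\chi$, and split $\ff_0$ into residue classes modulo its order. Comparing Riemann sums with integrals, we obtain
$$
\sum_{f\in\ff_0}\overline{\chi(f)}J(f)=\mathbf 1_{\chi(\ff_0)=1}\int_{\ff_0\otimes\R}J+o(\Xi).
$$
The left side is $O(\Xi)$ uniformly in $\chi$, so we may multiply by $C(\chi)$ and sum over $\chi$.

The characters trivial on $\ff_0$ are $f\mapsto\ee(a_1\cdot f(1,0)+a_2\cdot f(0,1))$, with $a_1,a_2\in(\Q/\Z)^R$. For them $C(\chi)=C_F(a_1)C_F(a_2)$, and these numbers add up to $\sing^2$. Finally, the integral of $J$ over $\ff_0\otimes\R$ is the density at the origin of the image of $\mathcal W_\lambda\,dx\,dy$ under $(F(x),F(y))$. This density equals $\iint\mathcal W_\lambda\,d\omega\,d\omega$.
\end{proof}

\subsection{Skew lattices}

Let $\lambda$ be skew and put $T=B/V$. Then $T\asymp U/H$, so $T\le B^{2\eps}$ and $V\ge B^{1/2}$. Since $\|p_2\|_\lambda=1/V$,
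$$|b|\le T,\qquad|b'-\lambda b|\le\delta T=o(1).$$
It follows that $b\ne0$. We may assume $1\le b\le T$, and then $b'\asymp b$. Moreover, for $T_0\geq1$,
\begin{equation}\label{meas}
\operatorname{meas}\{\lambda\in I\text{ skew}\;;\;T\le T_0\}\ll\delta T_0^2 .
\end{equation}
In particular, the skew $\lambda$ have total measure $O(B^{5\eps-1})$.

Fix $u$ with $|u|\ll U$. Let $\mathsf n(u)$ be the number of $v$ for which $x,y\in Z$ and $\mathcal W_\lambda(x,y)\ne0$; such $v$ satisfy $|v|\ll V$. Since $by-b'x=\pm u$, we may introduce the following integer polynomials in $v$:
\begin{equation}\label{GG}
G_i=F_i(x),\qquad G_i'=b^{d_i}F_i(y)-b'^{\,d_i}F_i(x)=F_i(b'x\pm u)-F_i(b'x).
\end{equation}
Their degrees are at most $d_i$ and $d_i-1$, and their parts of these degrees are $b^{d_i}F_i(v)$ and $\pm(bb')^{d_i-1}\partial_uF_i(v)$. We apply Section \ref{exp} with one block, of scale $V$. Since $|au|\ll B=TV$, condition (A1) holds for the $G_i$ with $L=T^d$. It holds for the $G_i'$ with $L=(1+U)T^{2d}$.

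\begin{lemma}\label{skewlemma}
The following bounds hold.
\begin{itemize}
\item[(1)] If $u$ is good, then $\mathsf n(u)\ll B^{1/3}V^{n-2D+R}\,\Pi^2$.
\item[(2)] For every $u$, $\mathsf n(u)\ll T^{-n/2}\nn$.
\item[(3)] If $u\ne0$ and $\psi\le B^{-1/R}$, then $\mathsf n(u)\ll B^{-\sigma}T^{-n/2}\nn$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The system of all the $G_i$ and $G_i'$ is admissible with $L=B^{5d\eps}$ and $r=r_0$. Indeed it has at most $2\ell$ distinct degrees, the sum of its degrees is $2D-R$, and $K=3D\kappa$. We have $L^\kappa\le V$ and $L^{\kappa(2R+1)}\le B^{1/3}$. The condition $x,y\in Z$ allows $O(\Pi^2)$ values of the system, and Proposition \ref{circle}(2) gives the result.

\smallskip
(2) The system $(G_i)$ is admissible with $L=T^d$ and $r=n-R$. Hence
$$\mathsf n(u)\ll T^{d\kappa(R+1)}V^{n-D}\Pi=T^{d\kappa(R+1)+D-n}\nn.$$
This suffices, because $d\kappa(R+1)+D+3\le n/2$.

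\smallskip
(3) Suppose first that $u\in\mathcal K$, and that some $v$ is counted. Since $x/B$ lies in a compact subset of $\oo$, there is an $i$ with $|\nabla F_i(x/B)\cdot u|\gg|u|$. The second expression for $G_i'$ in \eqref{GG} and Taylor's formula give $|G_i'|\gg(bB)^{d_i-1}$. The first expression gives $|G_i'|\ll b\psi(bB)^{d_i-1}$. As $b\psi\le B^{2\eps-1/R}\to0$, this is a contradiction. So $\mathsf n(u)=0$.

Now let $u\notin\mathcal K$. Then $G_1'$ has degree exactly $e=d_1-1\ge1$, which is less than the degree of every $G_i$. On the vectors counted, $|G_1'(v)|\le E'$ for a positive integer $E'\ll1+T^{d_1}E_1$.

Choose an integer vector $v_0$ of size $O(1)$ at which the leading part of $G_1'$ does not vanish. On each progression $v+\Z v_0$, the polynomial $G_1'$ has degree $e$ and a non-zero integer leading coefficient. It is therefore at most $2E'$ in absolute value at $O(E'^{1/e})$ points of the progression. Consequently
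\begin{equation}\label{sublevel}
\#\{|v|\ll V\;;\;|G_1'(v)|\le2E'\}\ll V^{n-1}E'^{1/e}\ll T^3B^{-1/(Rd)}V^n .
\end{equation}

Put $\mathsf t(j)=\max(0,2-|j|/E')$. By Fej\'er's formula, $\mathsf t(j)=\int_0^1\mathsf k(\beta)\ee(\beta j)d\beta$ for $j\in\Z$, where $\mathsf k\ge0$ has integral two. For a suitable fixed weight $W\ge0$, the number of $v$ counted with a given value of $(G_i(v))$ is at most
$$
\int_{(\R/\Z)^R}\Big|\sum_vW(v/V)\,\mathsf t(G_1'(v))\,\ee\Big(\sum_i\alpha_iG_i(v)\Big)\Big|\,d\alpha .
$$
Take $Y=T^dB^\sigma$, which satisfies $Y^\kappa\le V$. Outside $\mm(Y^\kappa)$, expand $\mathsf t$ and apply Proposition \ref{circle}(1) with $G_0=\beta G_1'$. On $\mm(Y^\kappa)$, use \eqref{sublevel}. The integral is
$$
\ll V^{n-D}\big(Y^{-1}+Y^{\kappa(R+1)}T^3B^{-1/(Rd)}\big)\ll V^{n-D}\,T^{d\kappa(R+1)+3}B^{-\sigma},
$$
because $\sigma(\kappa(R+1)+1)\le(R+2)/D^3\le1/(Rd)$. Sum over the $O(\Pi)$ values and conclude as in (2).
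\end{proof}

\begin{proof}[Proof of Proposition \ref{pairs}]
We estimate the contribution of the skew $\lambda$ to \eqref{lambda}, according to the nature of $u$.

\smallskip
\textit{Good $u$.} There are $O(U^n)$ of them, and none unless $U\gg1$. By Lemma \ref{skewlemma}(1) they contribute
$$\ll B^{1/3}T^{2D}H^R\,\Xi\ll B^{1/3+5D\eps}\,\Xi$$
to $\Sigma(\lambda)$. The skew $\lambda$ have measure $O(B^{5\eps-1})$, so the contribution to $\Sigma$ is $o(\Xi/\delta)=o(\nn)$.

\smallskip
\textit{The vector $u=0$.} Divide the range of $T\ge1$ into dyadic intervals. By \eqref{meas} and Lemma \ref{skewlemma}(2), the contribution to $\Sigma$ is
$$\ll\sum_{T\text{ dyadic}}T^{2-n/2}\nn\ll\nn.$$
The constants here do not depend on $A$.

\smallskip
\textit{Bad $u\ne0$.} By Lemma \ref{rank} their number is $O((T(1+H))^{r_0+R})$, and $r_0+R\le n/4$. The same dyadic summation bounds their contribution by $O((1+H)^{r_0+R}\nn)$. If $\psi\ge B^{-1/R}$, this is $O_A(\nn)$, because $H\ll_A1$. If $\psi\le B^{-1/R}$, Lemma \ref{skewlemma}(3) gains a further factor $B^{-\sigma}$. By \eqref{numbers} and \eqref{Hbounds} we have $(1+H)^{r_0+R}\ll B^{\sigma/2}$, so the contribution is then $o(\nn)$.

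\smallskip
Together with Lemma \ref{balup} and \eqref{Xi}, these bounds prove (1).

For (2), note that $\iint\mathcal W_\lambda\,d\omega\,d\omega\ll\Xi$ for every $\lambda\in I$. Indeed, the relevant $x$ have $\omega$-measure $O(B^{n-D})$, and for each $x$ the relevant $y$ have $\omega$-measure $O(H^{n-R}B^{R-D})$. We may therefore integrate the main term of Lemma \ref{balasym} over all of $I$, at a cost of $o(\Xi)$. The first identity in \eqref{lambda} and the homogeneity of $\omega$ give the stated main term. For fixed $A$, all the errors other than the one from $u=0$ are $o(\nn)$.
\end{proof}

\section{Diophantine approximation on $X$}\label{metric}

\subsection{A ubiquity lemma}

The following variant of the ubiquity theorems of \cite{BDV} requires only a global bound for pairs. Balls are taken in $\xx$, so that $\mu(\ball(\xi,r))\asymp r^m$ for $r\le1$.

\begin{lemma}\label{ubi}
Let $\Omega\subset\xx$ be open, let $\mathcal P_k$ be finite families of points of $\xx$, with repetitions allowed, and let $\rho_k\to0$. Suppose that:
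\begin{itemize}
\item[(a)] for some $c>0$ and all open $O\subset\Omega$, $\ \liminf\rho_k^m\,\#(\mathcal P_k\cap O)\ge c\,\mu(O)$;
\item[(b)] the number of pairs in $\mathcal P_k$ at distance at most $\rho_k$ is $O(\rho_k^{-m})$.
\end{itemize}
Let $r_k>0$ satisfy $\sum(r_k/\rho_k)^m=\infty$. Suppose that either $\sup\rho_{k+1}/\rho_k<1$ or $\sup r_{k+1}/r_k<1$. Then almost every point of $\Omega$ is within distance $r_k$ of $\mathcal P_k$ for infinitely many $k$.
\end{lemma}

\begin{proof}
If $r_k\ge\rho_k$ infinitely often, pass to a subsequence of such $k$ along which $\rho_k$ decreases geometrically, and replace $r_k$ by $\rho_k$. We may thus assume $r_k\le\rho_k$. Put $a_k=(r_k/\rho_k)^m$.

If the conclusion fails, there is a compact set $\mathcal Q\subset\Omega$ of positive measure which, for all large $k$, meets none of the balls $\ball(P,r_k)$ with $P\in\mathcal P_k$. Apply (a) to shrinking neighbourhoods of $\mathcal Q$. We obtain $\eta_k\to0$ such that $\gg\rho_k^{-m}$ members of $\mathcal P_k$ lie within $\eta_k$ of $\mathcal Q$. By (b) and Tur\'an's theorem, we can select $\asymp\rho_k^{-m}$ of them at mutual distances greater than $\rho_k$. Let $\mathcal A_k$ be the union of the balls of radius $r_k/2$ about the selected points. Then $\mu(\mathcal A_k)\asymp a_k$.

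A ball of $\mathcal A_j$ meets $O(1+(r_j/\rho_k)^m)$ balls of $\mathcal A_k$. Hence for $j<k$,
$$
\mu(\mathcal A_j\cap\mathcal A_k)\ll a_ja_k+(r_k/\rho_j)^m .
$$
The last term equals both $a_j(r_k/r_j)^m$ and $a_k(\rho_k/\rho_j)^m$. By the geometric decay, its sum over $j<k\le k_1$ is $O(\sum_{k\le k_1}a_k)$. The Kochen--Stone form of the Borel--Cantelli lemma now gives $\mu(\limsup\mathcal A_k)>0$. But $\limsup\mathcal A_k$ is disjoint from $\mathcal Q$, and it is contained in $\mathcal Q$ because $\eta_k+r_k\to0$. This is a contradiction.
\end{proof}

We also need the mass transference principle of Beresnevich and Velani \cite[Theorem 3]{BV}. Let $0<s\le m$, $\xi_j\in\xx$ and $t_j\to0$. If $\limsup\ball(\xi_j,t_j^{s/m})$ has full measure in $\xx$, then $\hh^s(\limsup\ball(\xi_j,t_j))=\hh^s(\xx)$.

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}

By monotonicity, the series in the two theorems converge if and only if, respectively,
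\begin{equation}\label{dyadic}
\sum_k\nn(2^k,0)\,\varphi(2^k)^s\qquad\text{and}\qquad\sum_k\nn(2^k,\psi(2^k))\,\big(\psi(2^k)/2^k\big)^s
\end{equation}
converge.

\medskip
\noindent\textbf{Convergence.} A rational point of height in $[2^k,2^{k+1})$ which lies within $\psi(2^k)/2^k$ of $X(\R)$ is represented by a vector in $Z(2^k,C\psi(2^k))$, for a constant $C$. If it lies on $X$, the vector belongs to $Z(2^k,0)$. Corollary \ref{first}(1) bounds the number of these vectors. The natural coverings of the two limsup sets then show that they have $\hh^s$-measure zero.

\medskip
\noindent\textbf{Divergence.} In Theorem \ref{T2} we may replace $\psi(q)$ by $\min(\psi(q),q^{-1/N})$. The second series in \eqref{dyadic} still diverges, because any term with $\psi(2^k)=2^{-k/N}$ is at least one. Define
$$
(\psi_k,t_k)=\begin{cases}\big(0,\ \varphi(2^k)\big)&\text{for Theorem \ref{T1}},\\[2pt]
\big(c_0\psi(2^k),\ c_0\psi(2^k)/2^k\big)&\text{for Theorem \ref{T2}},\end{cases}
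$$
where $c_0>0$ is a small constant. Put $\rho_k=\nn(2^k,\psi_k)^{-1/m}$ and $r_k=t_k^{s/m}$. Then $\sum(r_k/\rho_k)^m=\infty$. In the first case $\rho_k$ decreases geometrically, and in the second case $r_k$ does.

Let $Z_k$ be the set of $x\in Z(2^k,\psi_k)$ with $2^{k-1}\le|x|\le2^k$. For $x\in Z_k$ let $\xi(x)$ be a point of $\xx$ nearest to $\hat x$. Since $F$ is non-singular and the unit sphere is compact,
\begin{equation}\label{proj}
|\xi(x)-\hat x|\ll|F(\hat x)|\ll\psi_k/2^k\ll\rho_k ,
\end{equation}
the last inequality being \eqref{Hbounds} with $A=1$.

Let $\Omega\subset\xx$ be an open set whose closure lies in $\oo$. Let $\mathcal P_k$ be the family of those $\xi(x)$, $x\in Z_k$, which belong to $\Omega$. Condition (a) of Lemma \ref{ubi} follows from \eqref{proj} and Corollary \ref{first}(3), applied to weights which approximate from below the indicator function of $\{t\xi\;;\;\xi\in O,\ 1/2<t<1\}$ on the cone. Condition (b) follows from \eqref{proj} and Proposition \ref{pairs}(1). For this we take $A=1$, a weight $w$ equal to one near $\{t\xi\;;\;\xi\in\overline\Omega,\ 1/2\le t\le1\}$, and $\Theta$ equal to one on a sufficiently large ball.

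By Lemma \ref{open}, countably many such sets $\Omega$ cover almost all of $\xx$. So the limsup of the balls $\ball(\xi(x),r_k)$, $x\in Z_k$, has full measure. By mass transference, the limsup of the balls $\ball(\xi(x),t_k)$ has $\hh^s$-measure $\hh^s(\xx)$.

Let $\xi$ be a point of the latter set which does not represent a rational point. If $\xi\in\ball(\xi(x),t_k)$ with $x\in Z_k$, then $P=[x]$ has height at most $2^k$. In the first case $P\in X(\Q)$ and $\dist(\xi,P)\le\varphi(2^k)\le\varphi(\hgt P)$. In the second case, if $c_0$ is small, \eqref{proj} gives
$$\dist(\xi,P)\le\psi(2^k)/2^k\le\psi(\hgt P)/\hgt P.$$
These distances are non-zero and tend to zero, so infinitely many distinct $P$ occur. This proves both zero--full laws. The exponent and the dimension formulas follow by taking power functions. \qed

\subsection{Proof of Theorem \ref{T3}}

Here $\psi=0$, $\nn=B^{n-D}$ and $\rho=B^{-\beta_X}$. For a finite signed measure $\nu$ on $\xx$, put
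$$
\|\nu\|_\Delta=\Delta^{-m}\int_\xx|\nu(\ball(\xi,\Delta))|\,d\mu(\xi).
$$
By Fubini's theorem, this seminorm is at most a constant times the total variation of $\nu$. For a bounded function $w$ of bounded support, let $\nu_{B,w}$ be the measure which puts mass $w(x/B)/\nn$ at $\hat x$ for each non-zero $x\in Z$. Let $\nu_w$ be the image of $\sing\,w\,\omega$ under $x\mapsto\hat x$. We claim that
\begin{equation}\label{claim}
\|\nu_{B,w}-\nu_w\|_\Delta\to0\qquad\text{for every non-negative }w\in C_c^\infty(\oo).
\end{equation}

\smallskip
\textit{Step 1. The variance.} Drop the index $w$. Let $\vartheta\ge0$ be a smooth even function on $\R^n$, of integral one and supported in the unit ball. Fix $A\ge1$, and put $\delta=A\rho$, $\vartheta_\delta=\delta^{-n}\vartheta(\cdot/\delta)$ and $\Theta=\vartheta*\vartheta$. Define
$$
[\nu',\nu'']=\delta^{-m}\iint\Theta\Big(\frac{\xi-\xi'}\delta\Big)d\nu'(\xi)\,d\nu''(\xi').
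$$
Proposition \ref{pairs}(2) says that $[\nu_B,\nu_B]=[\nu,\nu]+O(A^{-m})$ for large $B$.

The measure $\nu$ has a continuous density on the compact manifold $\xx$. Hence $\delta^{-m}\int\Theta((\xi-\xi')/\delta)\,d\nu(\xi')$ converges, uniformly for $\xi\in\xx$, to a continuous function. Since $\nu_B\to\nu$ weakly by Corollary \ref{first}(2), we get $[\nu_B,\nu]=[\nu,\nu]+o(1)$. The function $g=(\nu_B-\nu)*\vartheta_\delta$ on $\R^n$ therefore satisfies
$$
\int|g|^2=\delta^{m-n}[\nu_B-\nu,\nu_B-\nu]\ll\delta^{m-n}A^{-m}.
$$
Its support has volume $O(\delta^{n-m})$. By the Cauchy--Schwarz inequality, $\int|g|\ll A^{-m/2}$.

\smallskip
\textit{Step 2. Larger balls.} For large $B$ we have $2\delta<\Delta$. Integrate $\nu_B*\vartheta_\delta$ over the Euclidean balls of centre $\xi$ and radii $\Delta\pm\delta$. Since $\nu_B$ and $\nu$ are positive, this gives
$$
|(\nu_B-\nu)(\ball(\xi,\Delta))|\le\nu\big(\ball(\xi,\Delta+2\delta)\setminus\ball(\xi,\Delta-2\delta)\big)+\int_{|z-\xi|\le2\Delta}|g(z)|\,dz .
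$$
The first term is $o(\Delta^m)$, because $\Delta\to0$ and $\delta/\Delta\to0$. Integrating over $\xi$, we obtain $\limsup\|\nu_B-\nu\|_\Delta\ll A^{-m/2}$. As $A$ is arbitrary, \eqref{claim} follows.

\smallskip
\textit{Step 3. Primitive vectors.} Let $w_j$ be the indicator function of the ball $|x|\le1/j$. By Corollary \ref{first}(1) and (2), the mass of $\nu_{B,w_j}$ tends to that of $\nu_{w_j}$. By Lemma \ref{open}, we can choose $0\le w\le w_j$ in $C_c^\infty(\oo)$ such that $\nu_{w_j}-\nu_w$ has arbitrarily small mass. The positive measure $\nu_{B,w_j}-\nu_{B,w}$ then also has small mass for large $B$. Hence \eqref{claim} holds for $w_j$.

By M\"obius inversion, the normalized counting measure of the primitive vectors of $Z$ with $|x|\le B$ is $\sum_j\mathrm{M\ddot ob}(j)\,\nu_{B,w_j}$. The $j$th term has total variation $O(j^{D-n})$, uniformly in $B$. The sum therefore converges, for the seminorms $\|\cdot\|_\Delta$, to
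$$
\sum_j\mathrm{M\ddot ob}(j)\,\nu_{w_j}=\frac{\sing}{(n-D)\,\zeta(n-D)}\,\mu .
$$
Let $\tau$ be the measure on $X(\R)$ which agrees locally with this one under the double cover. Rational points in a small ball of $X(\R)$ correspond bijectively to primitive vectors with direction in one of its two lifts, and $\tau(\ball(\xi,\Delta))\asymp\Delta^m$. The theorem follows. \qed

\begin{thebibliography}{FKMS}

\bibitem[BS]{BS} D. Badziahin, N. Shulga, \emph{Simultaneous Diophantine approximation on the three-dimensional Veronese curve: the complete Hausdorff dimension story}, arXiv:2608.25335.

\bibitem[Be]{Be} V. Beresnevich, \emph{Rational points near manifolds and metric Diophantine approximation}, Ann. of Math. 175 (2012), 187--235.

\bibitem[BD]{BD} V. Beresnevich, S. Datta, \emph{How close can rational points get to a manifold?}, arXiv:2610.06422.

\bibitem[BDV]{BDV} V. Beresnevich, D. Dickinson, S. Velani, \emph{Measure theoretic laws for lim sup sets}, Mem. Amer. Math. Soc. 179 (2006).

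\bibitem[BV]{BV} V. Beresnevich, S. Velani, \emph{A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures}, Ann. of Math. 164 (2006), 971--992.

\bibitem[BY]{BY} V. Beresnevich, L. Yang, \emph{Khintchine's theorem and Diophantine approximation on manifolds}, Acta Math. 231 (2023), 1--30.

\bibitem[BEL]{BEL} A. Bertram, L. Ein, R. Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. 4 (1991), 587--602.

\bibitem[Bi]{Bi} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A 265 (1962), 245--263.

\bibitem[Br1]{Br1} J. Brandes, \emph{Forms representing forms and linear spaces on hypersurfaces}, Proc. London Math. Soc. 108 (2014), 809--835.

\bibitem[Br2]{Br2} J. Brandes, \emph{The density of rational lines on hypersurfaces: a bihomogeneous perspective}, arXiv:2008.08962.

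\bibitem[BHB]{BHB} T. D. Browning, D. R. Heath-Brown, \emph{Forms in many variables and differing degrees}, J. Eur. Math. Soc. 19 (2017), 357--394.

\bibitem[BDL]{BDL} N. Budarina, D. Dickinson, J. Levesley, \emph{Simultaneous Diophantine approximation on polynomial curves}, Mathematika 56 (2010), 77--85.

\bibitem[Da]{Da} H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed., Cambridge University Press, 2005.

\bibitem[DD]{DD} H. Dickinson, M. M. Dodson, \emph{Simultaneous Diophantine approximation on the circle and Hausdorff dimension}, Math. Proc. Cambridge Philos. Soc. 130 (2001), 515--522.

\bibitem[Dr]{Dr} C. Dru\c tu, \emph{Diophantine approximation on rational quadrics}, Math. Ann. 333 (2005), 405--469.

\bibitem[FKMS]{FKMS} L. Fishman, D. Kleinbock, K. Merrill, D. Simmons, \emph{Intrinsic Diophantine approximation on quadric hypersurfaces}, arXiv:1405.7650.

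\bibitem[GGN]{GGN} A. Ghosh, A. Gorodnik, A. Nevo, \emph{Metric Diophantine approximation on homogeneous varieties}, arXiv:1205.4426.

\bibitem[Hu]{Hu} J.-J. Huang, \emph{The density of rational points near hypersurfaces}, Duke Math. J. 169 (2020), 2045--2077.

\bibitem[HSS]{HSS} Z. Huang, D. Schindler, A. Shute, \emph{Optimal quantitative weak approximation for projective quadrics}, arXiv:2405.05592.

\bibitem[KM]{KM} D. Kleinbock, K. Merrill, \emph{Rational approximation on spheres}, Israel J. Math. 209 (2015), 293--322.

\bibitem[dS]{dS} N. de Saxc\'e, \emph{Groupes arithm\'etiques et approximation diophantienne}, arXiv:2107.11543.

\bibitem[Sc]{Sc} D. Schindler, \emph{Bihomogeneous forms in many variables}, arXiv:1301.6516.

\bibitem[Ti]{Ti} M. H. Tiljeset, \emph{Intrinsic Diophantine approximation on general polynomial surfaces}, arXiv:1601.06547.

\end{thebibliography}
\end{document}
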